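\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Lv}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal symplectic fillings of $L$--spaces are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimal weak symplectic filling of a contact $L$--space can be deformed to a Stein filling. The same holds for the minimal strong fillings of any contact $3$--manifold whose Ozsv\'ath--Szab\'o invariant vanishes in reduced Floer homology.
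\end{abstract}

\maketitle

\section{Introduction}

A contact $3$--manifold can bound a symplectic $4$--manifold in several different senses. Stein fillings are the best understood, because they are described by Legendrian surgery diagrams and by products of positive Dehn twists. No such description is available for a general symplectic filling, so one would like to know when a filling is automatically Stein.

Throughout, $Y$ is a closed, connected, oriented $3$--manifold, $\xi$ is a positive cooriented contact structure, and Floer homology has coefficients in $\Z/2\Z$.

\begin{dfn}
A compact connected symplectic $4$--manifold $(W,\omega)$ with oriented boundary $Y$ is a \emph{weak filling} of $(Y,\xi)$ if $\omega|_\xi>0$. It is a \emph{strong filling} if near $Y$ the form $\omega$ has a primitive $\lambda$ which restricts to a contact form for $\xi$. It is an \emph{exact filling} if such a primitive exists on all of $W$. It is a \emph{Stein filling} if moreover $\lambda=-d\varphi\circ J$, where $J$ is a complex structure and $\varphi$ is a strictly plurisubharmonic function having $Y$ as its regular maximal level set.
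\end{dfn}

\begin{dfn}
A filling is \emph{minimal} if it contains no embedded symplectic sphere of square $-1$. A \emph{deformation} of a filling is a smooth path $(\omega_t,\xi_t)$ such that each $(W,\omega_t)$ is a weak filling of the contact manifold $(Y,\xi_t)$.
\end{dfn}

By Gray's theorem a deformation does not change the isotopy class of the contact structure. We have
\[
\{\text{Stein fillable}\}\subset\{\text{exactly fillable}\}\subset
\{\text{strongly fillable}\}\subset\{\text{weakly fillable}\}.
\]
The three inclusions are strict, by examples of Bowden \cite{bowden}, Ghiggini \cite{ghiggini} and Eliashberg \cite{el-torus} respectively. The purpose of this article is to show that examples like those of Ghiggini and Bowden can occur only in the presence of reduced Floer homology. Recall that an \emph{$L$--space} is a rational homology sphere whose reduced Heegaard Floer homology vanishes.

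\begin{theorem}\label{main}
Let $\xi$ be a contact structure on an $L$--space $Y$. Then every minimal weak filling of $(Y,\xi)$ can be deformed to a Stein filling. In particular, weak, strong, exact and Stein fillability are equivalent for contact structures on $L$--spaces.
\end{theorem}

This is a case of a result on arbitrary $3$--manifolds. It is stated in terms of the action of $U$ on the Ozsv\'ath--Szab\'o invariant $c^+(\xi)\in HF^+(-Y)$ of \cite{os-contact}.

\begin{theorem}\label{general}
Let $(Y,\xi)$ be a contact $3$--manifold.
\begin{enumerate}
\item If $c^+(\xi)$ lies in the image of $U$, then every exact filling of $(Y,\xi)$ can be deformed, through exact fillings, to a Stein filling.
\item If $c^+(\xi)$ lies in the image of $U^k$ for every $k$, then every minimal weak filling $(W,\omega)$ with $\omega|_Y$ exact can be deformed to a Stein filling. This includes all minimal strong fillings.
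\end{enumerate}
\end{theorem}

The hypothesis of (2) says that $c^+(\xi)$ vanishes in $HF_{\rm red}(-Y)$. Thus every strongly fillable contact structure without Stein fillings has non-zero reduced contact invariant. Bowden's examples show that the hypothesis of (1) cannot be dropped, and Ghiggini's examples, later extended by Min \cite{min}, do the same for (2). Eliashberg's examples on $T^3$ show that the exactness of $\omega|_Y$ is needed too.

We pass from (1) to (2) by the following theorem, whose proof uses no Floer theory.

\begin{theorem}\label{exact}
Every minimal weak filling $(W,\omega)$ with $b_2^+(W)=0$ and $\omega|_Y$ exact can be deformed to an exact filling.
\end{theorem}

Here are some consequences of Theorem \ref{main}.

\begin{cor}\label{consequences}
Let $\xi$ be a contact structure on an $L$--space $Y$.
\begin{enumerate}
\item Every weak filling $W$ of $(Y,\xi)$ has a handle decomposition with handles of index at most two. In particular $\pi_1(Y)\to\pi_1(W)$ is surjective.
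\item $\xi$ is weakly fillable if and only if it is supported by an open book whose monodromy is a product of positive Dehn twists.
\item If $\xi$ is supported by an open book whose page is a one-holed torus, then $\xi$ is weakly fillable if and only if the monodromy of that open book is a product of positive Dehn twists.
\end{enumerate}
\end{cor}

The closest earlier result is Wendl's theorem \cite{wendl} that minimal strong fillings of planar contact manifolds, and of $T^3$, can be deformed to Stein fillings. The planar case was extended to weak fillings by Niederkr\"uger and Wendl \cite{nw}, and the method was extended to spinal open books with a planar page in \cite{lvw}; see also \cite{mrw}. These proofs foliate the filling by holomorphic curves of genus zero, and they also produce a fibration on it, which our method does not. Planar contact structures satisfy the hypothesis of Theorem \ref{general}(2) by \cite{oss}, but the hypothesis is much weaker than planarity. For instance, all links of rational surface singularities are $L$--spaces \cite{nemethi}, while their canonical contact structures are planar only when the fundamental cycle is reduced \cite{ggp}. Double branched covers of non-split alternating links are also $L$--spaces \cite{os-double}, and Theorem \ref{main} applies to all their contact structures without any classification of them. In another direction, Lecuona and Lisca \cite{ll} proved that a Seifert manifold which carries a fillable contact structure also carries a Stein fillable one, possibly different. For holomorphic fillings, Stein fillability is a theorem of Bogomolov and de Oliveira \cite{bdo}.

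The main tools of this article are pseudoconcave sets and the Seiberg--Witten equations. Choose a compatible almost complex structure on an exact filling $W$. Either $W$ carries a strictly plurisubharmonic function, and then it deforms to a Stein filling, or it contains a compact set $\Lambda$ on which the maximum principle holds. We know nothing about the regularity of $\Lambda$. We show nevertheless that a holomorphic curve of bounded area either meets $\Lambda$ or stays a definite distance away from it. This splits the Seiberg--Witten moduli spaces in two. Counting only the solutions whose zeros stay away from $\Lambda$ gives a linear form on filtered Floer homology which is non-zero on the contact invariant and zero on the image of $U$. In this last step $\Lambda$ plays the role of a second boundary component of $W$. The model for it is the exclusion of fillings with disconnected boundary by McDuff \cite{mcduff} and by Ozsv\'ath and Szab\'o \cite{os-genus}.

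\section{Pseudoconcave sets and the construction of Stein structures}

In this section $(M,J)$ is an almost complex $4$--manifold without boundary, with a $J$--invariant Riemannian metric. We write $d^cf=-df\circ J$ and $\Lv f(v)=dd^cf(v,Jv)$. A smooth function $f$ is \emph{strictly plurisubharmonic} at $x$ if $\Lv f(v)>0$ for all non-zero $v\in T_xM$. In coordinates,
\begin{equation}\label{levi}
\Lv f(v)=D^2f(v,v)+D^2f(Jv,Jv)+df(B_x(v)),
\end{equation}
where $B_x(v)=(\partial_{Jv}J)v-(\partial_vJ)Jv$. For a function $\chi$ of one variable,
\begin{equation}\label{chain}
\Lv(\chi\circ f)(v)=\chi'(f)\,\Lv f(v)+\chi''(f)\bigl(df(v)^2+df(Jv)^2\bigr).
\end{equation}
These formulas hold in any dimension.

A \emph{$J$--curve} is the image of a proper $J$--holomorphic map from a possibly disconnected Riemann surface, non-constant on every component. It is \emph{closed} if the surface is compact and non-empty. Outside a discrete set of singular points a $J$--curve is an embedded surface; see \cite[Appendix E]{ms}.

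\subsection{Pseudoconcave sets}

\begin{dfn}
A closed set $A\subset M$ is \emph{pseudoconcave} if there is no point $x\in A$ and smooth function $f$, strictly plurisubharmonic at $x$, such that $f|_A$ has a local maximum at $x$.
\end{dfn}

In complex surfaces these are the local maximum sets of S\l odkowski \cite{slod}. A pseudoconcave set has no isolated points. Every $J$--curve is pseudoconcave, by the maximum principle for subharmonic functions.

Let $\mathbb P$ be the bundle of complex lines in $TM$. We write its points as $(x,P)$, and we identify $P$ with the unit bivector $v\wedge Jv$, where $v\in P$ is a unit vector. The next lemma is Sullivan's duality argument \cite{sullivan}; for complex manifolds see Sibony \cite{sibony}.

\begin{lemma}\label{duality}
\begin{enumerate}
\item Let $\nu$ be a finite positive measure on $\mathbb P$ with compact support, such that $\int dd^cf(P)\,d\nu=0$ for all $f\in C^\infty(M)$. Then the projection $\Lambda$ of its support to $M$ is pseudoconcave.
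\item Let $K\subset M$ be compact. Either some smooth function is strictly plurisubharmonic at every point of $K$, or $K$ contains a non-empty compact pseudoconcave set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $f$ is strictly plurisubharmonic at $x\in\Lambda$ and that $f|_\Lambda$ has a local maximum $f(x)=0$. Subtract from $f$ a small multiple of $\dist(x,\cdot)^2$. Then on a small closed ball $D$ about $x$ the function $f$ is strictly plurisubharmonic, and $f<-2\epsilon$ on $\Lambda\cap\partial D$ for some $\epsilon>0$. Let $\chi$ be convex and non-decreasing, zero on $(-\infty,-\epsilon]$, with $\chi'(0)>0$. There is a smooth function $g$ which near $\Lambda$ equals $\chi\circ f$ inside $D$ and zero outside $D$. By \eqref{chain}, $\Lv g$ is non-negative over $\Lambda$ and positive near $x$. Hence $\int dd^cg(P)\,d\nu>0$, a contradiction.

(2) If the first alternative fails, the functions $(x,P)\mapsto dd^cf(P)$ form a subspace of $C^0(\mathbb P|_K)$ which misses the open cone of positive functions. By the Hahn--Banach theorem this subspace is annihilated by a probability measure on $\mathbb P|_K$. Now apply (1).
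\end{proof}

\begin{prop}\label{stein}
Let $(W,d\lambda)$ be an exact filling, with a collar $[-\epsilon,0]\times Y$ on which $\lambda=e^s\lambda|_Y$. Let $J$ be a compatible almost complex structure on the completion of $W$ such that $d^c(e^s)=\lambda$ for $s\ge-\epsilon$. If $W$ contains no non-empty compact pseudoconcave set, then it can be deformed, through exact fillings, to a Stein filling.
\end{prop}

\begin{proof}
Lemma \ref{duality} gives a strictly plurisubharmonic function $\psi$ on $W$. After scaling it and adding a constant, $e^{-2\epsilon/3}<\psi<e^{-\epsilon/3}$. Let $\varphi$ be a regularised maximum of $\psi$ and $e^s$ on the collar, and let $\varphi=\psi$ elsewhere. A regularised maximum is a convex function whose partial derivatives are non-negative with sum $1$. The two-variable form of \eqref{chain} therefore shows that $\varphi$ is strictly plurisubharmonic. It equals $e^s$ near $Y$, and we perturb it in the interior to be Morse.

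The form $dd^c\varphi$ tames $J$. The Liouville vector field $Z$ of $d^c\varphi$ satisfies $d\varphi(Z)=dd^c\varphi(Z,JZ)$, so it is gradient-like for $\varphi$. Hence $(W,d^c\varphi,\varphi)$ is a Weinstein domain. The forms $(1-t)\lambda+t\,d^c\varphi$ agree with $\lambda$ near $Y$ and their differentials tame $J$, so they give a path of exact fillings. Finally, every Weinstein domain is homotopic to a Stein domain \cite[Theorem 1.1]{ce}.
\end{proof}

\subsection{Holomorphic curves near a pseudoconcave set}

The goal of this subsection is the following statement.

\begin{prop}\label{gap}
Suppose that $J$ is compatible with a symplectic form $\omega$ and that $M$ contains no closed $J$--curve. Let $\Lambda\subset M$ be a compact pseudoconcave set and let $L>0$. Then there is $\delta_0>0$ such that every $J$--curve $C\subset M$ with $\int_C\omega\le L$ either meets $\Lambda$ or satisfies $\dist(C,\Lambda)\ge\delta_0$.
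\end{prop}

In $\C^2$, the function $-\log\dist(\cdot,A)$ is plurisubharmonic off a pseudoconcave set $A$, by Oka's lemma. We obtain a substitute by doubling the variables, as in the theory of viscosity solutions.

\begin{lemma}\label{twopoint}
Let $A_1,A_2\subset M$ be pseudoconcave. Let $F$ be a smooth function near $(x_1,x_2)\in A_1\times A_2$ whose restriction to $A_1\times A_2$ has a local maximum there. Suppose that both partial differentials $d_1F$ and $d_2F$ are non-zero at this point. Let $v_i\in T_{x_i}M$ satisfy $d_iF(v_i)=d_iF(Jv_i)=0$. Then, for the product almost complex structure,
\[\Lv F\bigl((v_1,v_2)\bigr)\le0.\]
\end{lemma}

\begin{proof}
We work in coordinates. For a pseudoconcave set $A$, let $\mathcal J(A)$ be the set of triples $(x,p,S)$, with $x\in A$, $p$ a linear form and $S$ a quadratic form, such that
\[
p(z-x)+\tfrac12S(z-x)\ge -o(|z-x|^2)\qquad\text{as } z\to x,\ z\in A.
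\]
We claim that for such a triple with $p\ne0$,
\begin{equation}\label{jet}
S(v)+S(Jv)+p(B_x(v))\ge0\qquad\text{whenever } p(v)=p(Jv)=0.
\end{equation}
Indeed, for $\eta>0$ the function $f(z)=-p(z-x)-\frac12S(z-x)-\eta|z-x|^2$ has a local maximum on $A$ at $x$. Since $\dim M=4$, the vectors $v$ in \eqref{jet} form a single complex line. If \eqref{jet} failed, $\Lv f$ would be positive on this line for small $\eta$, by \eqref{levi}. Then $e^{Nf}$ would be strictly plurisubharmonic at $x$ for large $N$, by \eqref{chain}, which is impossible. The line depends continuously on $(x,p)$ for $p\neq0$. So \eqref{jet} also holds for the triples with $p\neq 0$ in the closure of $\mathcal J(A)$.

Now apply the theorem on sums \cite[Theorem 3.2]{cil} to the zero functions on the locally compact sets $A_1$ and $A_2$, with test function $-F$. Put $H=-D^2F(x_1,x_2)$. The theorem gives, for every $\epsilon>0$, quadratic forms $S_1,S_2$ such that $(x_i,-d_iF,S_i)$ lies in the closure of $\mathcal J(A_i)$ and $S_1\oplus S_2\le H+\epsilon H^2$. Adding the two inequalities \eqref{jet} and using \eqref{levi} gives $\Lv F((v_1,v_2))\le O(\epsilon)$. Let $\epsilon\to0$.
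\end{proof}

\begin{lemma}\label{continuity}
Let $\Lambda$ be a compact pseudoconcave set. Let $A_n$ be pseudoconcave sets disjoint from $\Lambda$, with $\dist(A_n,\Lambda)\to0$. Let $K$ be the set of points of $\Lambda$ which are accumulation points of sequences $x_n\in A_n$. Then $K$ contains a non-empty compact pseudoconcave set.
\end{lemma}

\begin{proof}
The set $K$ is compact. If the conclusion fails, Lemma \ref{duality} gives a smooth function $\psi\ge0$ and a constant $c_1>0$ such that $\Lv\psi(v)\ge c_1|v|^2$ near $K$. Put $h=e^{N\psi}$, with $N$ to be fixed below, and
\[F(x,y)=h(x)-\log\dist(x,y).\]
Let $V$ be a compact neighbourhood of $\Lambda$, and let $(x_n,y_n)$ be a maximum point of $F$ on $(A_n\cap V)\times\Lambda$. The maximum tends to infinity, so $\dist(x_n,y_n)\to0$ and all accumulation points of $(x_n)$ lie in $K$. Fix a large $n$ and write $x=x_n$, $y=y_n$ and $\delta=\dist(x,y)$. Then $(x,y)$ is a local maximum of $F$ on $A_n\times\Lambda$. In the estimates below the implied constants depend only on $V$, $J$ and the metric, and not on $N$ or $n$.

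Use geodesic normal coordinates centred at $x$ in which $J(0)=i$. Then $y=\delta e$ with $|e|=1$, and
\[d_1F=dh+\delta^{-1}\langle e,\cdot\rangle,\qquad d_2F=-\delta^{-1}\langle e,\cdot\rangle .\]
Both are non-zero if $n$ is large. Choose a unit vector $v$ with $d_1F(v)=d_1F(iv)=0$, and put
\[m=\bigl(dh(v)^2+dh(iv)^2\bigr)^{1/2}.\]
Write $v=v'+v''$ with $v'\in\C e$ and $v''\perp\C e$. Then $|v'|=\delta m$. Since $J(y)=i+O(\delta)$, there is a real number $t=O(\delta)$ such that $w=v''+t\,ie$ satisfies $\langle e,J(y)w\rangle=0$. Also $\langle e,w\rangle=0$. Lemma \ref{twopoint} gives
\begin{equation}\label{nonpos}
\Lv F\bigl((v,w)\bigr)\le0.
\end{equation}

We now estimate the left-hand side from below. We have
\[w-v=\delta a,\qquad J(y)w-iv=\delta(ia+b),\]
where $a\in\C e$, $|a|=O(1+m)$ and $|b|=O(1)$. In normal coordinates the smooth function $\dist(x',y')^2-|x'-y'|^2$ vanishes to fourth order at $(0,0)$. Hence the first two derivatives of $\log\dist(x',y')-\log|x'-y'|$ at $(0,\delta e)$ are $O(1)$. The Hessian of $-\log|z|$ at $\delta e$ is $\delta^{-2}Q$, where $Q(z)=2\langle e,z\rangle^2-|z|^2$. Therefore \eqref{levi} gives
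\[
\Lv F\bigl((v,w)\bigr)=\Lv h(v)+Q(a)+Q(ia+b)+\delta^{-1}\langle e,B_0(v)-B_y(w)\rangle+O(1).
\]
Because $a\in\C e$, we have $Q(a)+Q(ia)=0$, and so $Q(a)+Q(ia+b)=O(1+m)$. Moreover $|B_0(v)-B_y(w)|=O(\delta+|w-v|)$. Thus there is a constant $c_0$, independent of $N$ and $n$, such that
\[\Lv F\bigl((v,w)\bigr)\ge\Lv h(v)-c_0(1+m).\]
Write $m=Nh\,m_\psi$, where $m_\psi^2=d\psi(v)^2+d\psi(iv)^2$. By \eqref{chain} the right-hand side is at least
\[
Nh\,(c_1+Nm_\psi^2-c_0m_\psi)-c_0\ \ge\ h\,\Bigl(Nc_1-\frac{c_0^2}{4}\Bigr)-c_0 .
\]
Since $h\ge1$, this is positive if $N$ was chosen with $Nc_1>c_0+c_0^2/4$. That contradicts \eqref{nonpos}.
\end{proof}

\begin{lemma}\label{incurve}
If a $J$--curve $C$ contains a non-empty compact pseudoconcave set $\Lambda$, then it contains a closed $J$--curve.
\end{lemma}

\begin{proof}
Let $C^*$ be the set of non-singular points of $C$. We claim that $\Lambda\cap C^*$ is open in $C^*$. If not, take a holomorphic coordinate $z$ on $C^*$ near a boundary point of $\Lambda\cap C^*$. Take a point $z_0\notin\Lambda$ close to that boundary point, and a point $z_1\in\Lambda$ nearest to $z_0$. The function $|z-z_0|^{-2}$ is strictly subharmonic, and its restriction to $\Lambda$ has a local maximum at $z_1$. Extend it to a neighbourhood of $z_1$ in $M$ and add a large multiple of $\dist(\cdot,C)^2$. At $z_1$ the form $\Lv(\dist(\cdot,C)^2)$ is non-negative and vanishes only on $TC$. So the sum is strictly plurisubharmonic at $z_1$, a contradiction.

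Since $\Lambda$ has no isolated points, it meets $C^*$. It therefore contains a connected component of $C^*$, and hence the image of a component of the domain of $C$. That component is compact, because $\Lambda$ is compact and the parametrisation is proper.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Otherwise there are $J$--curves $C_n$ of area at most $L$, disjoint from $\Lambda$, with $\dist(C_n,\Lambda)\to0$. We use Taubes's version of Gromov compactness \cite[Proposition 3.3]{taubes-cpt}, which needs an area bound but no genus bound. It says that a subsequence converges to a $J$--curve $C$, in the Hausdorff sense on compact subsets of $M$. The set $K$ which Lemma \ref{continuity} associates to this subsequence lies in $C$. By Lemmas \ref{continuity} and \ref{incurve}, $C$ contains a closed $J$--curve, contrary to the hypothesis.
\end{proof}

\section{Construction of the exact fillings}

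In this section we prove Theorem \ref{exact}. Let $(M,\omega)$ be a symplectic $4$--manifold with a compatible $J$ and the associated metric. A finite positive measure $\nu$ on $\mathbb P$ with compact support defines a current
\[T_\nu(\beta)=\int\beta(P)\,d\nu(x,P),\qquad\beta\in\Omega^2(M).\]
If $T_\nu$ is closed, it has a homology class $[T_\nu]\in H_2(M;\R)$.

\begin{prop}\label{negative}
If $T_\nu$ is closed and $[T_\nu]^2<0$, then $M$ contains a closed $J$--curve.
\end{prop}

For K\"ahler surfaces this follows from theorems of Siu \cite{siu} and Demailly \cite{demailly}. Almost complex analogues of that theory have been developed in connection with Donaldson's question on tamed and compatible forms; see \cite{twzz} and, for the solution of that question, \cite{openai}. We make no claim of priority for the proposition, and we give a direct proof.

\begin{proof}
Let $\mu$ be the projection of $\nu$ to $M$. Double integrals are taken over pairs $(x,P)$, $(y,Q)$ with respect to $\nu\times\nu$, and $\rho=\rho_x(y)=\dist(x,y)$. The symbol $\perp$ denotes the component orthogonal to $Q$. For small $\rho$, let $\Pi$ be parallel transport from $y$ to $x$, and put $\theta=|P-\Pi Q|$.

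\emph{Step 1: densities.} For a vector field $Z$ and a unit vector $v$ we have $(\nabla_Z\omega)(v,Jv)=0$, and hence $d(\iota_Z\omega)(Q)=\dv_QZ$. Since $T_\nu$ is closed,
\begin{equation}\label{stationary}
\int\dv_QZ\,d\nu(y,Q)=0 .
\end{equation}
So $\nu$ is a stationary varifold. The monotonicity formula (\cite[Section 5]{allard}, \cite[Sections 17 and 40]{simon}) gives constants $C$ and $r_0$ such that, for all $x$ in the support of $\mu$ and all $r>0$,
\[
\mu(B_r(x))\le Cr^2,\qquad\int_{\rho_x<r_0}\frac{|(\nabla\rho_x)^\perp|^2}{\rho_x^2}\,d\nu(y,Q)\le C .
\]
It also shows that the density $\Theta(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ exists everywhere. By dominated convergence,
\begin{equation}\label{radial}
\iint_{\rho<r}|(\nabla\rho_x)^\perp|^2=o(r^2)\qquad\text{as } r\to0.
\end{equation}

\emph{Step 2: the self-intersection.} Embed a neighbourhood of the support of $\mu$ isometrically in a closed oriented Riemannian $4$--manifold, and let $K_t$ be the heat kernel on $2$--forms there. The heat flow preserves the homology class of a closed current and commutes with the Hodge star. Hence
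\[[T_\nu]^2=\iint\langle K_t(x,y)Q,*P\rangle\qquad\text{for all } t>0 .\]
Near the diagonal,
\[K_t=(4\pi t)^{-2}e^{-\rho^2/4t}\bigl(\Pi+O(\rho^2+t)\bigr)+O(t),\]
and away from it $K_t=O(t)$; see \cite[Theorem 2.30]{bgv}. The self-dual and anti-self-dual parts of a unit simple bivector both have squared norm $\frac12$. The self-dual part of a complex line is $\omega/2$. Therefore
\[
\langle\Pi Q,*P\rangle=\tfrac12\theta^2-|P^+-\Pi Q^+|^2=\tfrac12\theta^2+O(\rho^2).
\]
Taking $t=r^2$, we find constants $c,C'>0$ such that for small $r$
\begin{equation}\label{heat}
c\,r^{-4}\iint_{\rho<r}\theta^2\ \le\ [T_\nu]^2+C'\int G_r\,d\mu+C'r^2,
\end{equation}
where $G_r(x)=r^{-2}\int e^{-\rho_x^2/8r^2}d\mu$. By Step 1, the functions $G_r$ are uniformly bounded, and $G_r(x)\to0$ if $\Theta(x)=0$. Since $[T_\nu]^2<0$, inequality \eqref{heat} shows that $\Theta>0$ on a set of positive $\mu$--measure. It also shows that
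\begin{equation}\label{angle}
\iint_{\rho<r}\theta^2=O(r^4).
\end{equation}

\emph{Step 3: the current $f(\Theta)T_\nu$ is closed for every smooth $f\colon\R\to\R$.} Choose a smooth function $\chi\ge0$ on $[0,\infty)$, constant near $0$ and supported in $[0,1)$, with $\int_{\R^2}\chi(|z|)\,dz=1$. The functions
\[\Theta_r(x)=r^{-2}\int\chi(\rho_x/r)\,d\mu\]
are smooth. On the support of $\mu$ they are uniformly bounded and converge pointwise to $\Theta$. Let $v\in P$ be a unit vector at $x$, and extend it to a vector field $V$ by parallel transport along the geodesics from $x$. Then $|\nabla V|=O(\rho)$, and
\[d\Theta_r(v)=-r^{-3}\int\chi'(\rho_x/r)\,\langle\nabla\rho_x,V\rangle\,d\nu(y,Q).\]
Split $\nabla\rho_x$ into its components tangent and orthogonal to $Q$. By \eqref{stationary} with $Z=\chi(\rho_x/r)V$, the tangent component contributes $r^{-2}\int\chi(\rho_x/r)\dv_QV\,d\nu=O(r)$. For the orthogonal component we use $|V^\perp|=|v\wedge(\Pi Q-P)|\le\theta$. Integrating over $(x,P)$ gives
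\[
\int\bigl|d\Theta_r|_P\bigr|\,d\nu(x,P)\ \le\ O(r^{-3})\iint_{\rho<r}\theta\,|(\nabla\rho_x)^\perp|+O(r).
\]
This tends to zero by the Cauchy--Schwarz inequality, \eqref{radial} and \eqref{angle}. For every $1$--form $\eta$,
\[
0=T_\nu\bigl(d(f(\Theta_r)\eta)\bigr)=\int f(\Theta_r)\,d\eta(P)\,d\nu+\int f'(\Theta_r)\,(d\Theta_r\wedge\eta)(P)\,d\nu .
\]
Letting $r\to0$ gives $\int f(\Theta)\,d\eta(P)\,d\nu=0$, as claimed.

\emph{Step 4: the curve.} Choose $\epsilon>0$ with $\mu\{\Theta>\epsilon\}>0$. Let $f(t)=1/t$ for $t>\epsilon$, and $f(t)=0$ otherwise. This is a bounded pointwise limit of smooth functions, so by Step 3 the measure $\nu'=f(\Theta)\nu$ defines a non-zero closed current. As in Step 1, $\nu'$ is a stationary varifold. By the Lebesgue--Besicovitch differentiation theorem, its density is $f(\Theta)\Theta=1$ at $\nu'$--almost every point. Allard's rectifiability theorem (\cite[Section 5.5]{allard}, \cite[Theorem 42.4]{simon}) then says that $\nu'$ is the varifold of a rectifiable set with multiplicity one. Hence $T_{\nu'}$ is a compactly supported integral cycle whose tangent planes are positively oriented complex lines. By the theorem of Rivi\`ere and Tian \cite{rt}, such a cycle is the current of integration over a closed $J$--curve.
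\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
The intersection form of $W$ is negative semidefinite. So a class of square zero lies in its radical, which is the image of $H_2(Y;\R)$. Since $\omega|_Y$ is exact, it follows that
\begin{equation}\label{neg}
A\in H_2(W;\R),\quad\langle[\omega],A\rangle\ne0\quad\Longrightarrow\quad A^2<0 .
\end{equation}

Enlarge $W$ slightly to an open symplectic manifold, and choose a compatible $J$ which preserves $\xi$. Let $u$ be a defining function for $Y$ which is negative inside $W$. Then $d^cu|_Y$ is a contact form for $\xi$, and $\Lv u>0$ on $\xi$. After replacing $u$ by $e^{Nu}-1$, we may assume that $u$ is strictly plurisubharmonic on a collar $\{-\epsilon\le u\le0\}$. Every compact pseudoconcave subset of $W$, and in particular every closed $J$--curve in $W$, is then disjoint from $\{u>-\epsilon\}$.

Perturb $J$ slightly, away from $Y$, so that all simple closed curves in $W$ are regular \cite[Chapter 3]{ms}. A connected simple curve of genus $g$ in a class $A$ then has $g-1+c_1(A)\ge0$. The adjunction formula gives
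\[A^2=c_1(A)+2g-2+2\delta\ge g-1+2\delta,\]
where the integer $\delta\ge0$ vanishes only for embedded curves. By \eqref{neg}, the curve must be an embedded sphere of square $-1$. Since $W$ is minimal, it contains no closed $J$--curve.

We claim that there is a $1$--form $\eta$ on $W$ such that $d\eta$ tames $J$. Otherwise the Hahn--Banach theorem gives a probability measure $\nu$ on $\mathbb P|_W$ such that $T_\nu$ is closed. By Lemma \ref{duality}(1), it is supported over the interior of $W$. Since $T_\nu(\omega)=1$, \eqref{neg} gives $[T_\nu]^2<0$. Proposition \ref{negative}, applied to the interior of $W$, now gives a closed $J$--curve. This contradiction proves the claim.

Let $\chi$ be convex and non-decreasing, zero near $-\epsilon$, with $\chi'(0)=1$. Put $\lambda=\eta+N\,d^c(\chi\circ u)$. For every $N\ge0$ the form $d\lambda$ tames $J$. Hence so do the forms $(1-t)\omega+t\,d\lambda$, and they give a path of weak fillings of $(Y,\xi)$. If $N$ is large, then on $Y$
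\[(s\eta+N\,d^cu)\wedge d(s'\eta+N\,d^cu)>0\qquad\text{for all } s,s'\in[0,1].\]
So the kernels of $(s\eta+N\,d^cu)|_Y$ are contact structures weakly filled by $(W,d\lambda)$. For $s=0$ we have $\xi$, and for $s=1$ the filling is exact.
\end{proof}

\section{Overview of the contact invariant and of instantons}

This section collects the results from Floer theory that we need. None of them is new.

\subsection{The contact invariant}

We take the sum of each Floer group over all $Spin^c$--structures.

\begin{theorem}[\cite{cgh,taubes-ech}]\label{iso}
There are $U$--equivariant isomorphisms
\[HF^+(-Y)\cong ECH(Y,\xi)\cong\widehat{HM}{}^{-*}(Y)\cong\check{HM}_*(-Y).\]
They identify $c^+(\xi)$ with the class $[\emptyset]$ of the empty set of Reeb orbits and with the contact invariant in monopole Floer homology.
\end{theorem}

The following is a version of \cite[Theorems 1.4 and 4.2]{os-genus}.

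\begin{prop}\label{bplus}
Suppose that $c^+(\xi)$ lies in the image of $U^k$ for all $k$. Then $b_2^+(W)=0$ for every weak filling $(W,\omega)$ of $(Y,\xi)$ with $\omega|_Y$ exact.
\end{prop}

\begin{proof}
By \cite[Proposition 4.1]{el-fill} we may assume that the filling is strong. The complement of a Darboux ball in $W$ induces a map $\check{HM}(-Y)\to\check{HM}(-S^3)$. This map sends the contact invariant of $\xi$ to that of the standard sphere \cite[Theorem 1]{echeverria}, which is non-zero. By hypothesis the invariant of $\xi$ comes from $\overline{HM}(-Y)$. But a cobordism with $b_2^+>0$ induces the zero map on $\overline{HM}$ \cite[Proposition 3.5.2]{km}.
\end{proof}

\subsection{Instantons on exact cobordisms}\label{instantons}

We follow Hutchings and Taubes \cite{ht}. Let $(X,\lambda)$ be an exact symplectic cobordism with convex boundary $(Y_+,\lambda_+)$ and concave boundary $(Y_-,\lambda_-)$. Assume that $Y_\pm$ are connected and that $\lambda_\pm$ are non-degenerate. Choose generic cylindrical almost complex structures $J_\pm$ on $\R\times Y_\pm$, and a number $L>0$ which is not the action of an orbit set. The generators of action less than $L$ span a subcomplex of the $ECH$ complex. Its homology $ECH^L$ has a $U$--map, and $ECH$ is the direct limit of these modules as $L\to\infty$.

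A small change of $(\lambda_\pm,J_\pm)$ near the orbits of action less than $L$ puts them in a normal form called \emph{$L$--flat}, without changing the modules $ECH^L$. We assume that this has been done, and that $\lambda$ has been adjusted near $\partial X$ accordingly. Let $J$ be any compatible almost complex structure on the completion $\overline X$ which agrees with $J_\pm$ on the ends and on a collar of $\partial X$.

These data define Taubes's perturbation of the Seiberg--Witten equations on $Y_\pm$, on $\R\times Y_\pm$ and on $\overline X$. It depends on a large parameter $r$. A small generic \emph{abstract perturbation} is added to obtain transversality. Solutions on the $4$--manifolds which converge on the ends are called \emph{instantons}. The spinor of an instanton has two components $(\alpha,\beta)$, where $\alpha$ is a section of a Hermitian line bundle. The function $|\alpha|$ is gauge invariant.

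\begin{theorem}[{\cite{taubes-ech}; see also \cite[Sections 2 and 3]{ht}}]\label{complex}
For $r$ large, the solutions on $Y_\pm$ of energy less than $2\pi L$ are irreducible and non-degenerate, and they span a subcomplex $C_\pm$ of the Seiberg--Witten Floer cochain complex. A bijection of generators, which preserves relative gradings up to sign, identifies $C_\pm$ with the complex defining $ECH^L(Y_\pm,\lambda_\pm)$. The induced isomorphism on homology commutes with $U$.
\end{theorem}

The differential $\partial$ of $C_+$ counts index one instantons on $\R\times Y_+$ modulo translation. The chain map $U$ counts index two instantons such that $\alpha(0,y)=0$, for a fixed generic $y\in Y_+$. We denote by $e_\pm\in C_\pm$ the generator corresponding to the empty set. For a generator $c$ of $C_+$, let $\M_k(c)$ be the moduli space of index $k$ instantons on $\overline X$, in all $Spin^c$--structures, with limit $c$ on the convex end and $e_-$ on the concave end.

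\begin{theorem}[Hutchings--Taubes \cite{ht}]\label{ht}
Let $\delta>0$. If $r$ is large enough, and the abstract perturbations are generic and small enough, then the following hold for all generators $c$ of $C_+$ and all $k\le2$.
\begin{enumerate}
\item $\M_k(c)$ is a $k$--manifold. It is compactified by broken instantons as in \cite[Section 24]{km}, and these break only along generators of $C_+$ and $C_-$.
\item $\M_0(e_+)$ has an odd number of points.
\item For each instanton in $\M_k(c)$ there is a possibly empty $J$--curve $C\subset\overline X$, with $\int_{C\cap X}d\lambda\le L$, such that
\begin{enumerate}
\item every point of $X$ where $|\alpha|\le\frac12$ is within $\delta$ of $C$;
\item every point of $C\cap X$ is within $\delta$ of a point where $|\alpha|\le\frac14$.
\end{enumerate}
If $c=e_+$, then $C$ is empty.
\end{enumerate}
\end{theorem}

We indicate where these statements are found. Part (2) is part (ii) of the Holomorphic Curves axiom of \cite[Theorem 1.9]{ht} for the empty orbit sets, since the cobordism map is defined by counting index zero instantons.

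Parts (1) and (3) combine the compactness and gluing theory of \cite{km} with \cite[Proposition 7.1]{ht}. That proposition concerns an instanton without abstract perturbation whose limit on the convex end has energy at most $2\pi L$, and which has index bounded below or action difference $O(r)$. For large $r$ it asserts three things. The limit on the concave end has energy at most $2\pi L+\delta$. The points where $|\alpha|\le1-\delta$ lie within $O(r^{-1/2})$ of $\alpha^{-1}(0)$. Finally, level by level, $\alpha^{-1}(0)$ is $\delta$--close in the Hausdorff sense to a broken $J$--curve, whose orbit set on the convex end is the one determined by the limit of the instanton. Our curve $C$ is the level in $\overline X$. Its area bound, and its emptiness for $c=e_+$, follow from Stokes's theorem.

Abstract perturbations are treated in the proof of \cite[Proposition 5.2]{ht}. When $r$ is fixed and the perturbation tends to zero, perturbed instantons subconverge to a broken unperturbed instanton, and Proposition 7.1 applies to its pieces. Only a bound on the index enters there, so index two is covered along with indices zero and one. Since $|\alpha|$ converges uniformly on $X$, we obtain (3), with $\frac12$ and $\frac14$ in place of $1-\delta$ and $0$.

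\section{Proof of the Stein fillability}

The remaining ingredient is that a compact pseudoconcave set prevents the contact invariant from being divisible by $U$.

\begin{prop}\label{key}
Let $(W,d\lambda)$ be an exact filling of $(Y,\xi)$, and let $J$ be a compatible almost complex structure on its completion. If $W$ contains a non-empty compact pseudoconcave set $\Lambda$, then $c^+(\xi)$ is not in the image of $U$.
\end{prop}

\begin{proof}
Suppose that $c^+(\xi)$ is in the image of $U$.

\emph{Step 1: the cobordism.} Enlarge $W$ inside its completion to a domain whose boundary $Y_+\cong Y$ carries a non-degenerate contact form. Remove a small irrational symplectic ellipsoid from the added collar. Near the ellipsoid, add an exact form to $\lambda$ so that it becomes the standard Liouville form. We obtain an exact cobordism $X$, with $Y_-=S^3$, which contains $W$ in its interior. By Theorem \ref{iso}, we can choose $L$ so large that $[\emptyset]$ is in the image of $U$ on $ECH^L(Y_+,\lambda_+)$. We make the choices of Subsection \ref{instantons} without changing $\lambda$ or $J$ near $W$. By Theorem \ref{complex}, for large $r$ there are $z,b\in C_+$ such that
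\begin{equation}\label{divisible}
\partial z=0,\qquad Uz=e_++\partial b .
\end{equation}
The Reeb orbits of the ellipsoid are elliptic, so all generators of $C_-$ have gradings of the same parity. Hence a non-constant instanton on $\R\times Y_-$ between two of them has index at least two.

\emph{Step 2: splitting the moduli spaces.} Since $X$ is exact, it contains no closed $J$--curve. Apply Proposition \ref{gap} to the interior of $X$, and decrease the resulting $\delta_0$ so that $\delta_0<\dist(\Lambda,\partial X)$. This number does not depend on $r$. Let $N$ be the closed $\delta_0/2$--neighbourhood of $\Lambda$. Fix $r$ and the perturbations so that Theorem \ref{ht} holds with $\delta=\delta_0/4$.

Consider an instanton in $\M_k(c)$, $k\le2$, and its curve $C$. If $C$ meets $\Lambda$, then $\min_N|\alpha|\le\frac14$ by (3b). Otherwise $\dist(C,\Lambda)\ge\delta_0$. Then no point of $N$ is within $\delta$ of $C$, and $\min_N|\alpha|>\frac12$ by (3a). Thus the continuous function $\min_N|\alpha|$ takes no value in $(\frac14,\frac12]$, and
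\[\M'_k(c)=\bigl\{\mathfrak d\in\M_k(c):\ \min\nolimits_N|\alpha|>\tfrac12\bigr\}\]
is a union of components of $\M_k(c)$.

This splitting is compatible with breaking. Indeed, suppose that a sequence in $\M_k(c)$ converges to a broken instanton whose piece on $\overline X$ is $\mathfrak d\in\M_j(c')$. Then $|\alpha|$ converges uniformly on $N$. So the sequence eventually lies in $\M'_k(c)$ if and only if $\mathfrak d\in\M'_j(c')$.

Define a linear map $\phi\colon C_+\to\Z/2\Z$ by $\phi(c)=\#\M'_0(c)$. The curves associated to $\M_0(e_+)$ are empty, so $\M'_0(e_+)=\M_0(e_+)$. By Theorem \ref{ht}(2),
\begin{equation}\label{one}
\phi(e_+)=1 .
\end{equation}
By Step 1, a sequence in $\M'_1(c)$ cannot break on the concave end. So the ends of $\M'_1(c)$ correspond to the pairs consisting of a point of some $\M'_0(c')$ and an instanton counted by $\langle\partial c,c'\rangle$. The number of ends is even, and therefore
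\begin{equation}\label{cocycle}
\phi\circ\partial=0 .
\end{equation}

\emph{Step 3: moving the base point to $\Lambda$.} We use the chain homotopy which shows that cobordism maps commute with $U$ (see \cite[Section 25]{km} and \cite[Theorem 2.3]{qech}), restricted to the components $\M'_k(c)$. Choose a path $\gamma\colon[0,\infty)\to\overline X$ with $\gamma(0)\in\Lambda$, and with $\gamma(t)=(t,y)$ in the convex end for large $t$. Put
\[\mathcal Z_k(c)=\{(\mathfrak d,t)\in\M'_k(c)\times[0,\infty):\ \alpha(\gamma(t))=0\}.\]
This is the zero set of a section of a complex line bundle. As usual we make the section transverse by a small perturbation compatible with breaking, so that $\dim\mathcal Z_k(c)=k-1$. On $\M'_k(c)$ we have $|\alpha(\gamma(0))|>\frac12$. Hence \emph{$\mathcal Z_k(c)$ has no point with $t=0$}, before or after the perturbation.

The set $\mathcal Z_0(c)$ is empty. By genericity, no instanton of index at most one on $\R\times Y_+$ has a zero of $\alpha$ on $\R\times\{y\}$. It follows that $\mathcal Z_1(c)$ is compact, hence finite. Define $\kappa\colon C_+\to\Z/2\Z$ by $\kappa(c)=\#\mathcal Z_1(c)$.

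The $1$--manifold $\mathcal Z_2(c)$ has no boundary, and it has two kinds of ends. If $t$ stays bounded along an end, the piece of the limit on $\overline X$ has a zero on $\gamma$, so it has index at least one. The limit then consists of a point of some $\mathcal Z_1(c')$ and one more instanton, of index one. By Step 1 the latter lies on $\R\times Y_+$. If instead $t\to\infty$, the limit contains an instanton on $\R\times Y_+$ with $\alpha(0,y)=0$. That instanton has index two, and the remaining piece lies in some $\M'_0(c')$. By gluing and by Step 2, each configuration of either kind is the limit of exactly one end. Counting the ends gives
\begin{equation}\label{homotopy}
\kappa\circ\partial+\phi\circ U=0 .
\end{equation}

Combining \eqref{divisible}, \eqref{one}, \eqref{cocycle} and \eqref{homotopy}, we get
\[1=\phi(e_+)=\phi(Uz)+\phi(\partial b)=\kappa(\partial z)=0,\]
which is absurd.
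\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
(1) Given an exact filling $W$, choose $J$ as in Proposition \ref{stein}. By Proposition \ref{key}, $W$ contains no non-empty compact pseudoconcave set. So Proposition \ref{stein} applies.

(2) By Proposition \ref{bplus}, $b_2^+(W)=0$. By Theorem \ref{exact}, the filling deforms to an exact filling of a contact structure isotopic to $\xi$. Now apply (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $Y$ is an $L$--space, then $U$ is surjective on $HF^+(-Y)$ and $H^2(Y;\R)=0$. So Theorem \ref{general}(2) applies to every minimal weak filling. Any weak filling becomes minimal after finitely many symplectic blow-downs, which do not affect the boundary. Hence every weakly fillable contact structure on $Y$ is Stein fillable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
By Theorem \ref{main}, $W$ is diffeomorphic to a blow-up of a Stein domain. A Stein domain has handles of index at most two, and each blow-up adds one $2$--handle. This proves (1). The condition in (2) characterises Stein fillability on any $3$--manifold \cite{lp,ao,giroux}. The condition in (3) characterises it on $L$--spaces, by a theorem of Lisca \cite{lisca}. So both statements follow from Theorem \ref{main}.
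\end{proof}

\begin{rem}
In the proof of Proposition \ref{key}, the set $\Lambda$ has the same effect as a second convex boundary component of $W$. We do not know whether this can be made literal: if $(Y,\xi)$ has an exact filling which cannot be deformed to a Stein filling, must it be a boundary component of a connected symplectic manifold with disconnected convex boundary? We also do not know whether the conclusion of Theorem \ref{general}(2) holds under the weaker hypothesis of Theorem \ref{general}(1). The proof shows that it does for fillings with $b_2^+=0$.
\end{rem}

\end{document}
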